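\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inte}{\operatorname{int}}

\title[Surface gravity and cosmic no-hair]{Surface gravity, the stability of horizons\\ and the static cosmic no-hair conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
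\begin{abstract}
We prove the static cosmic no-hair conjecture of Boucher, Gibbons and Horowitz for cosmological horizons: a compact three-dimensional electrostatic system whose horizon is connected and is an unstable minimal surface is the de Sitter system. This follows from a theorem on static vacuum systems with any number of horizons and any topology. Apart from the de Sitter system, the Nariai system and its quotient, every horizon of largest surface gravity is strictly stable. Hence a cosmological horizon is strictly colder than the hottest black hole it surrounds, and these three systems are the only ones with a globally hyperbolic extension that is future null complete. The proof combines a lower bound of Hamilton--Ivey type for the curvature of the optical metric with a fourth-order expansion at the horizon. The case of a ball bounded by a strictly stable horizon, which would be a single black hole in a closed universe, remains open.
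\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $(M^3,g)$ be a compact, connected, orientable Riemannian manifold with non-empty boundary, and let $V\in C^\infty(M)$ be positive in $\inte M$ and zero on $\partial M$. We call $(M,g,V)$ a \emph{static vacuum system} with cosmological constant $\Lambda$ if
\begin{equation}\label{eq:static}
\Hess V=V(\Ric-\Lambda g),\qquad \Delta V=-\Lambda V .
\end{equation}
This says that the \emph{static spacetime} $(\R\times\inte M,-V^2dt^2+g)$ is Einstein with constant $\Lambda$, and it forces $\Lambda>0$. Each component $S$ of $\partial M$ is called a \emph{horizon}. It is totally geodesic, and $|\nabla V|$ is a positive constant $\kappa_S$ on it, the \emph{surface gravity}, which is proportional to its Hawking temperature. Potentials that differ by a constant factor are identified. More generally, $(M,g,V,E)$ is a compact \emph{electrostatic system} \cite{CLS24,Far26} if $E$ is a vector field with $\dv E=0$ and $d(VE^\flat)=0$, and \eqref{eq:static} is replaced by
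\[
\Hess V=V\bigl(\Ric-\Lambda g+2E^\flat\otimes E^\flat-|E|^2g\bigr),\qquad \Delta V=(|E|^2-\Lambda)V .
\]

Boucher, Gibbons and Horowitz \cite{BGH84} conjectured that the round hemisphere, that is, the de Sitter system, is the only static vacuum system bounded by a single cosmological horizon. In the geometric literature this \emph{static cosmic no-hair conjecture} is usually stated for simply connected $M$ with connected boundary. It is known for locally conformally flat metrics \cite{Kob82,Laf83}, when $\Lambda|\partial M|\ge4\pi$ \cite{BGH84,Shen97,Amb17}, and when the surface gravity does not exceed the de Sitter value \cite{BM18}. The axially symmetric case follows from recent work on torus-invariant Einstein metrics on $\Sph^4$ \cite{CD26,BL26}. With more horizons, uniqueness fails. Following numerical work of Dias, Gibbons, Santos and Way \cite{DGSW23}, systems with several black holes have been constructed by LeFloch and Rozoy \cite{LR26}, McCormick \cite{McC26} and Ozuch \cite{Ozu26}.

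The two physical kinds of horizon can be told apart by their stability as minimal surfaces. A strictly stable horizon has trapped surfaces immediately to its future, as a black hole does. Immediately to the future of an unstable horizon there are surfaces with both null expansions positive, as in de Sitter space (Lemma~\ref{lem:trapped}). We therefore call a horizon \emph{cosmological} if it is unstable. There is at most one such horizon \cite{Amb17,CLS24}.

Rocha de Farias \cite[Theorem~7]{Far26} showed that a compact electrostatic system with connected horizon has $E\equiv0$, and that it falls into one of three cases:
\begin{enumerate}
\item[(a)] $M$ is a ball and the horizon is unstable;
\item[(b)] $M$ is a ball and the horizon is stable;
\item[(c)] $M$ is not simply connected and the horizon is stable.
\end{enumerate}
Case (c) occurs, and the first open problem of \cite{Far26} asks whether de Sitter is the only system in cases (a) and (b). We settle case (a), the one in which there is a cosmological horizon, and we show that in case (b) the horizon would be strictly stable. We do not exclude case (b).

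\subsection{Horizons of largest surface gravity}

Our main result makes no assumption on the number of horizons or on the topology. The models are recalled in Section~\ref{sec:models}.

\begin{thmx}[Horizons of largest surface gravity]\label{thm:main}
Let $(M,g,V)$ be a static vacuum system, and let $S$ be a horizon with $\kappa_S\ge\kappa_{S'}$ for every horizon $S'$. Then exactly one of the following holds:
\begin{enumerate}
\item[(i)] $S$ is unstable, and $(M,g,V)$ is the de Sitter system;
\item[(ii)] $S$ is stable but not strictly stable, and $(M,g,V)$ is the Nariai system or its quotient;
\item[(iii)] $S$ is strictly stable.
\end{enumerate}
In cases (ii) and (iii) the Gaussian curvature $K$ of $S$ is larger than $\Lambda/3$, and the function $u=(K-\Lambda/3)^{-1/3}$ satisfies
\begin{equation}\label{eq:matrix}
\Hess_Su\le\tfrac12(K-\Lambda)\,u\,g_S .
\end{equation}
\end{thmx}

The Jacobi operator of a horizon is $\Delta_S+\Lambda-K$. So the trace of \eqref{eq:matrix} says that $u$ is a positive supersolution of the Jacobi equation, and this is the source of stability.

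\begin{corollary}\label{cor:cold}
In a static vacuum system with at least two horizons, the surface gravity of a cosmological horizon is strictly smaller than that of some strictly stable horizon.
\end{corollary}

Thus vacuum black holes cannot be in thermal equilibrium with a cosmological horizon, whatever their number, size or position. Charged black holes can (Remark~\ref{rem:charge}).

\subsection{Connected horizon}

\begin{thmx}[Cosmic no-hair]\label{thm:nohair}
For a compact electrostatic system $(M,g,V,E)$ with connected horizon, the following are equivalent:
\begin{enumerate}
\item[(i)] it is the de Sitter system;
\item[(ii)] $\partial M$ is unstable;
\item[(iii)] $\inte M$ contains no closed embedded minimal surface.
\end{enumerate}
\end{thmx}

No symmetry, pinching or size condition is imposed. Condition (iii) is the analogue of the assumption, familiar from the Penrose inequality, that the horizon is the only minimal surface. The implication from (ii) to (i) fails in higher dimensions (Remark~\ref{rem:dimension}).

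\subsection{Complete spacetimes and closed manifolds}

By a \emph{globally hyperbolic extension} of $(M,g,V)$ we mean a smooth, connected, globally hyperbolic spacetime $(\mathcal N^4,\gamma)$ with the following properties. It satisfies the null energy condition, it contains the static spacetime as an open subset, and the inclusion of $\{0\}\times\inte M$ extends to a smooth embedding of $M$ in a smooth spacelike Cauchy hypersurface. Matter is allowed outside the static region.

\begin{thmx}[Complete extensions]\label{thm:complete}
A static vacuum system has a future null geodesically complete globally hyperbolic extension if and only if it is the de Sitter system, the Nariai system or its quotient.
\end{thmx}

Every other static vacuum system therefore has a singularity behind one of its horizons. Theorem~\ref{thm:main} also bears on the question of Fischer and Marsden \cite{FM75} about closed manifolds at which the linearized scalar curvature map is not surjective.

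\begin{corollary}\label{cor:closed}
Let $(N^3,g)$ be closed, connected and orientable, and suppose that the equation $\Hess V-(\Delta V)g-V\Ric=0$ has a non-constant solution. Then either $(N,g)$ is a round sphere, or some component of $V^{-1}(0)$ is a stable totally geodesic two-sphere.
\end{corollary}

\subsection{The optical metric}

The results above rest on an estimate for the \emph{optical metric} $V^{-2}g$, whose geodesics are the spatial paths of light rays. It is complete on $\inte M$, and its curvature tends to $-\kappa_S^2$ at a horizon $S$.

\begin{thmx}[Curvature estimate]\label{thm:optical}
Let $(M,g,V)$ be a static vacuum system and let $\kappa$ be its largest surface gravity. Then the sectional curvature of $V^{-2}g$ is at least $-\kappa^2$. Equivalently,
\begin{equation}\label{eq:optical}
2V\Hess V\le\bigl(\kappa^2-|\nabla V|^2-\Lambda V^2\bigr)g .
\end{equation}
\end{thmx}

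\subsection{Relation to previous work}

The result closest to Theorem~\ref{thm:nohair} is the gap theorem of Ambrozio \cite[Theorem~D]{Amb17}, extended to arbitrary topology and to electrostatic systems in \cite{Far26}: if the horizon is connected, then either the system is de Sitter or $\Lambda|\partial M|\le4\pi$. A horizon with $\Lambda|\partial M|>4\pi$ is unstable, as one sees by testing with a constant. Instability, however, gives no lower bound for the area, so the gap theorem does not exclude case (a). Theorem~\ref{thm:main} recovers this gap by a different method (Remark~\ref{rem:gap}).

The trace of \eqref{eq:optical} is the classical inequality $|\nabla V|^2+\frac\Lambda3V^2\le\kappa^2$, which goes back to \cite{BGH84}. Borghini and Mazzieri \cite{BM18,BM20} sharpened it by comparison with Schwarzschild--de Sitter systems; see also \cite{BCM19}. They sort horizons into types by their normalized surface gravity, and they suggest that these types should correspond to stability and instability. Such scalar estimates control the curvature of the horizon. The tensor estimate \eqref{eq:optical} controls two more derivatives, which is what the Jacobi operator requires. For Theorem~\ref{thm:complete}, compare the characterization of de Sitter space by a null line \cite{GS07}, which assumes a regular conformal infinity.

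Several ingredients come from elsewhere. Codazzi tensors like the one in Lemma~\ref{lem:codazzi} are known for three-dimensional Ricci solitons \cite{CMM15} and quasi-Einstein manifolds \cite{KS19}, and we claim no novelty for that lemma. The minimum principle for its least eigenvalue is modelled on the estimate of Hamilton and Ivey \cite{Ham95,Ive93}, by which compact three-dimensional solitons have non-negative curvature. The power $1/3$ of the Weyl curvature is familiar from the theory of Einstein four-manifolds \cite{Der83,GL99}.

\subsection{Strategy and organization}

In Section~\ref{sec:prelim} we write the curvature of the optical metric as a tensor $B$ which is Codazzi for $g$, and in Section~\ref{sec:models} we compute $B$ on the models. Section~\ref{sec:minimum} proves Theorem~\ref{thm:optical}. The Simons identity for $B$ has a term of the wrong sign, which we cancel exactly by choosing the first derivative of the test vector field. In Section~\ref{sec:proofs} we expand the non-negative tensor $B+\kappa^2g$ at a horizon of surface gravity $\kappa$. Its normal, mixed and tangential parts vanish to orders two, three and four, and the Cauchy--Schwarz inequality between their leading coefficients is \eqref{eq:matrix}. This gives Theorems~\ref{thm:main} and~\ref{thm:nohair}. Section~\ref{sec:applications} proves Theorem~\ref{thm:complete} and Corollary~\ref{cor:closed}, and Section~\ref{sec:final} discusses what remains open.

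\section{Static vacuum systems: general properties}\label{sec:prelim}

\subsection{Conventions}

From now on we rescale $g$ so that $\Lambda=3$. Symmetric $2$-tensors are identified with endomorphisms, and $\nu$ is the inward unit normal of $\partial M$. The Jacobi operator of a horizon $S$ is $L_S=\Delta_S+\Ric(\nu,\nu)$, and $\lambda_1(S)$ is the least eigenvalue of $-L_S$. We call $S$ \emph{unstable}, \emph{stable} or \emph{strictly stable} if $\lambda_1(S)<0$, $\lambda_1(S)\ge0$ or $\lambda_1(S)>0$, respectively. We set
\begin{equation}\label{eq:defs}
T=2g-\Ric,\qquad P=|\nabla V|^2+V^2,\qquad B=2V^2T-Pg .
\end{equation}

\subsection{Basic identities}

\begin{lemma}\label{lem:basic}
Let $(M,g,V)$ be a static vacuum system.
\begin{enumerate}
\item[(i)] $\tr T=0$, $\dv T=0$ and $\Hess V=-V(T+g)$. The plane orthogonal to a unit vector $e$ has sectional curvature $1+T(e,e)$.
\item[(ii)] $\nabla P=-2V\,T(\nabla V)$, and $\dv(V^{-1}\nabla P)=2V|T|^2$ in $\inte M$.
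\item[(iii)] Every horizon $S$ is totally geodesic. Along $S$ we have $\nabla V=\kappa_S\nu$, with $\kappa_S$ a positive constant, and $B=-\kappa_S^2g$.
\item[(iv)] In $\inte M$, the plane orthogonal to a $g$-unit vector $e$ has sectional curvature $B(e,e)$ for the metric $V^{-2}g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Tracing \eqref{eq:static} gives $R_g=6$. The rest follows from the contracted Bianchi identity and from the formula $R_g/2-\Ric(e,e)$ for the sectional curvature in dimension three.

(ii) We have $\nabla P=2\Hess V(\nabla V)+2V\nabla V=-2V\,T(\nabla V)$, and $\dv(T(\nabla V))=\langle T,\Hess V\rangle=-V|T|^2$.

(iii) By the Hopf lemma $\nabla V\neq0$ on $\partial M$, and $\Hess V=0$ there by (i).

(iv) By the conformal change formula and (i), this curvature is
\[
V^2\bigl(1+T(e,e)\bigr)+V\bigl(\Delta V-\Hess V(e,e)\bigr)-|\nabla V|^2=2V^2T(e,e)-P.\qedhere
\]
\end{proof}

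\begin{lemma}\label{lem:codazzi}
$B$ is a Codazzi tensor for $g$, that is, $\nabla_iB_{jk}=\nabla_jB_{ik}$. Moreover
\begin{equation}\label{eq:divB}
\dv B=\nabla\tr B=6V\,T(\nabla V).
\end{equation}
\end{lemma}

\begin{proof}
Write $V_i$ and $V_{ij}$ for the components of $\nabla V$ and $\Hess V$ in an orthonormal frame, and set $w_i=\sum_lV_{il}V_l+3VV_i$. By Lemma~\ref{lem:basic}(i),
\begin{equation}\label{eq:BHess}
B=-2V\Hess V-(|\nabla V|^2+3V^2)g ,
\end{equation}
and therefore
\begin{equation}\label{eq:curlB}
\nabla_iB_{jk}-\nabla_jB_{ik}=-2V(\nabla_iV_{jk}-\nabla_jV_{ik})-2(V_iV_{jk}-V_jV_{ik})-2(w_ig_{jk}-w_jg_{ik}).
\end{equation}
In dimension three the curvature tensor is determined by the Schouten tensor $\sigma=\Ric-\frac32g$, so the Ricci identity reads
\[
\nabla_iV_{jk}-\nabla_jV_{ik}=V_j\sigma_{ik}-V_i\sigma_{jk}+\sigma(\nabla V)_j\,g_{ik}-\sigma(\nabla V)_i\,g_{jk}.
\]
Since $V\sigma=\Hess V+\frac32Vg$, multiplication by $V$ gives
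\[
V(\nabla_iV_{jk}-\nabla_jV_{ik})=V_jV_{ik}-V_iV_{jk}+w_jg_{ik}-w_ig_{jk}.
\]
Hence \eqref{eq:curlB} vanishes. Its trace gives $\dv B=\nabla\tr B$, and $\tr B=-3P$, so \eqref{eq:divB} follows from Lemma~\ref{lem:basic}(ii).
\end{proof}

\subsection{Results from the literature}

We use the following four results.

\begin{theorem}[{\cite[Theorems~7 and~2]{Far26}}]\label{thm:Far}
\leavevmode
\begin{enumerate}
\item[(i)] A compact electrostatic system with connected, non-empty boundary has $E\equiv0$.
\item[(ii)] A static vacuum system whose interior contains a closed, embedded, orientable, locally area-minimizing surface is the Nariai system or its quotient.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Rei77}]\label{thm:Reilly}
If a compact connected Riemannian manifold with boundary carries a function $V$, positive in the interior and zero on the boundary, with $\Hess V=-Vg$, then it is the unit hemisphere and $V$ is a multiple of the height function.
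\end{theorem}

\begin{theorem}[\cite{BE87}]\label{thm:KW}
If $X$ is a conformal vector field on a closed surface with Gaussian curvature $K$, then $\int X(K)=0$.
\end{theorem}

\begin{theorem}[{\cite[Section~2]{Son23}}]\label{thm:Song}
A compact connected Riemannian $3$-manifold whose boundary is a non-empty, strictly stable minimal surface contains a closed embedded minimal surface in its interior.
\end{theorem}

The last result is proved in \cite{Son23} for minimal boundaries with a contracting neighborhood. For a strictly stable boundary, the normal graphs of small multiples of the first eigenfunction provide one.

\section{Standard models}\label{sec:models}

The \emph{de Sitter system} is the unit hemisphere with $V$ the height function. Here $T=0$, $\kappa=1$ and $B+\kappa^2g=0$. The horizon has $L_S=\Delta_S+2$, so $\lambda_1(S)=-2$.

The \emph{Nariai system} is
\[
M=[0,\pi/\sqrt3]\times\Sph^2,\qquad g=ds^2+\tfrac13g_{\Sph^2},\qquad V=\sin(\sqrt3\,s).
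\]
Here $T$ has eigenvalues $2,-1,-1$, both horizons have $\kappa^2=3$, and $B+\kappa^2g=6V^2ds^2$. Since $L_S=\Delta_S$, we have $\lambda_1(S)=0$. By \emph{its quotient} we mean the quotient by $(s,p)\mapsto(\pi/\sqrt3-s,-p)$, which has a single horizon \cite{Amb17}.

\begin{remark}[Local equality]\label{rem:equality}
Let $f=1-2m/r-r^2$ with $m>0$. On $\{f>0\}$, the pair
\[
g=f^{-1}dr^2+f\,dz^2+r^2d\theta^2,\qquad V=r\sin\theta,\qquad 0\le\theta\le\pi,
\]
is a local solution of \eqref{eq:static}. It is the Riemannian Schwarzschild--de Sitter metric, regarded as static with respect to a rotation. The surface $\{\theta=0\}$ has surface gravity $1$ and $K=1+2m/r^3$, so $u$ is a multiple of $r$, and $\Hess_Sr=\frac12f'g_S=\frac12(K-3)r\,g_S$. Thus equality holds in \eqref{eq:matrix} with $K$ non-constant. The tensor $B+g$ has rank one at every interior point, which explains the exact cancellation in the next section.
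\end{remark}

\section{The minimum principle}\label{sec:minimum}

We work in $\inte M$ and write $a=\nabla\log V$. By Lemma~\ref{lem:basic}(i),
\begin{equation}\label{eq:a}
\nabla a=-T-g-a\otimes a,\qquad \dv a=-3-|a|^2 .
\end{equation}

\begin{lemma}\label{lem:simons}
Let $e_1,e_2,e_3$ be an orthonormal basis of eigenvectors of $T$ at a point of $\inte M$, with eigenvalues $\tau_1,\tau_2,\tau_3$, and let $a_1=\langle a,e_1\rangle$. Then
\begin{equation}\label{eq:simons}
(\Delta B)(e_1,e_1)=3(\nabla_aB)(e_1,e_1)-12V^2\tau_1a_1^2-4V^2(\tau_2-\tau_1)(\tau_3-\tau_1).
\end{equation}
\end{lemma}

\begin{proof}
The basis also diagonalizes $B$. Commuting derivatives and using the Codazzi equation twice gives the Simons identity
\[
(\Delta B)(e_1,e_1)=\Hess(\tr B)(e_1,e_1)+\sum_{j=2}^3K_{1j}(B_{11}-B_{jj}),
\]
where $K_{12}=1+\tau_3$ and $K_{13}=1+\tau_2$ are sectional curvatures. Since $\tau_2+\tau_3=-\tau_1$, the sum equals
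\[
2V^2\bigl[(1+\tau_3)(\tau_1-\tau_2)+(1+\tau_2)(\tau_1-\tau_3)\bigr]=2V^2\bigl(3\tau_1-\tau_1^2-2\tau_2\tau_3\bigr).
\]
By \eqref{eq:divB} and \eqref{eq:defs}, $\nabla\tr B=3(B+Pg)(a)$. We differentiate this in the direction $e_1$. The Codazzi equation gives $(\nabla_{e_1}B)(a,e_1)=(\nabla_aB)(e_1,e_1)$, Lemma~\ref{lem:basic}(ii) gives $e_1(P)=-2V^2\tau_1a_1$, and $B+Pg=2V^2T$. With \eqref{eq:a} we obtain
\[
\Hess(\tr B)(e_1,e_1)=3(\nabla_aB)(e_1,e_1)-6V^2\tau_1a_1^2-6V^2\tau_1(1+\tau_1+a_1^2).
\]
In the total, the terms without $a$ add up to $-4V^2(2\tau_1^2+\tau_2\tau_3)$, and $2\tau_1^2+\tau_2\tau_3=(\tau_2-\tau_1)(\tau_3-\tau_1)$.
\end{proof}

Let $\beta_{\min}$ denote the least eigenvalue of $B$. It is a continuous function on $M$. When $\tau_1$ is the least eigenvalue of $T$ we have $\tau_1\le0$, so the second term on the right of \eqref{eq:simons} has the wrong sign for a minimum principle. The next proof removes it, with no assumption on the multiplicity of $\tau_1$.

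\begin{proposition}\label{prop:minimum}
For every $\varepsilon>0$, the function $\beta_{\min}+\varepsilon\log V$ has no local minimum in $\inte M$.
\end{proposition}

\begin{proof}
Suppose that it has one at $x$, with value $c$, and set
\[
\varphi=c-\varepsilon\log V,\qquad Z=B-\varphi g .
\]
Then $Z\ge0$ near $x$. Choose a basis at $x$ as in Lemma~\ref{lem:simons}, with $\tau_1\le\tau_2\le\tau_3$, so that $Z(e_1,\cdot)=0$ at $x$. By \eqref{eq:a},
\[
\nabla\varphi=-\varepsilon a,\qquad \Delta\varphi=\varepsilon(3+|a|^2).
\]
Let $Y$ be a smooth vector field near $x$ with
\[
Y(x)=e_1,\qquad \nabla Y(x)=a_1\,\mathrm{Id}.
\]
The function $Z(Y,Y)$ is non-negative and vanishes at $x$. Since $Z(e_1,\cdot)=0$, the first and second derivative tests at $x$ give
\begin{gather}
(\nabla Z)(e_1,e_1)=0,\label{eq:first}\\
0\le(\Delta Z)(e_1,e_1)+4a_1(\dv Z)(e_1)+2a_1^2\tr Z.\label{eq:second}
\end{gather}
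From \eqref{eq:first} we get $(\nabla_aB)(e_1,e_1)=\langle a,\nabla\varphi\rangle=-\varepsilon|a|^2$. Therefore, by \eqref{eq:simons} and \eqref{eq:divB},
\begin{align*}
(\Delta Z)(e_1,e_1)&=-12V^2\tau_1a_1^2-4V^2(\tau_2-\tau_1)(\tau_3-\tau_1)-\varepsilon(3+4|a|^2),\\
(\dv Z)(e_1)&=6V^2\tau_1a_1+\varepsilon a_1,\\
\tr Z&=2V^2\textstyle\sum_j(\tau_j-\tau_1)=-6V^2\tau_1 .
\end{align*}
In \eqref{eq:second} the coefficient of $V^2\tau_1a_1^2$ is $-12+24-12=0$. What remains is
\[
0\le-4V^2(\tau_2-\tau_1)(\tau_3-\tau_1)-4\varepsilon(|a|^2-a_1^2)-3\varepsilon ,
\]
and the right-hand side is negative. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optical}]
Fix a small $\delta>0$. By Proposition~\ref{prop:minimum}, the minimum of $\beta_{\min}+\varepsilon\log V$ over the compact set $\{V\ge\delta\}$ is attained on $\{V=\delta\}$. Letting $\varepsilon\to0$, we get $\beta_{\min}\ge\min_{\{V=\delta\}}\beta_{\min}$ on $\{V\ge\delta\}$. Letting $\delta\to0$ and using Lemma~\ref{lem:basic}(iii),
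\[
\beta_{\min}\ge\min_{\partial M}\beta_{\min}=-\kappa^2\quad\text{on }M.
\]
Thus $B+\kappa^2g\ge0$. By Lemma~\ref{lem:basic}(iv) this is the curvature bound, and by \eqref{eq:BHess} it is \eqref{eq:optical}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:nohair}}\label{sec:proofs}

In this section $\kappa$ is the largest surface gravity and $S$ is a horizon with $\kappa_S=\kappa$. In $\inte M$ we define
\[
q=\frac{\kappa^2-P}{V^2},\qquad Q=qg+2T .
\]
Then $B+\kappa^2g=V^2Q$, so $Q\ge0$ by Theorem~\ref{thm:optical}. Let $s$ be the distance to $S$. The symbol $O(s^k)$ denotes $s^k$ times a tensor which is smooth up to $S$, so tangential derivatives preserve it.

\begin{lemma}\label{lem:q}
\leavevmode
\begin{enumerate}
\item[(i)] In $\inte M$ we have $q\ge0$, $T\le qg$ and $|T|^2\le\frac32q^2$.
\item[(ii)] $V\nabla q=-2(qg-T)(\nabla V)$. In particular, $q$ is non-increasing along the integral curves of $\nabla V$.
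\item[(iii)] $\dv(V^3\nabla q)=V^3(6q-2|T|^2)$.
\item[(iv)] $q$ extends smoothly to $S$, where $q=T(\nu,\nu)=K-1$. Moreover $L_S=\Delta_S+2-q$.
\item[(v)] Either $q>0$ on $S$, or $(M,g,V)$ is the de Sitter system.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $Q\ge0$ and $\tr Q=3q$, we have $q\ge0$ and $2(qg-T)=(\tr Q)g-Q\ge0$. Also $3q^2+4|T|^2=|Q|^2\le(\tr Q)^2=9q^2$.

(ii) Differentiate $V^2q=\kappa^2-P$ and use Lemma~\ref{lem:basic}(ii) and item (i).

(iii) By Lemma~\ref{lem:basic}(ii),
\[
-2V|T|^2=\dv\bigl(V^{-1}\nabla(V^2q)\bigr)=V\Delta q+3\langle\nabla V,\nabla q\rangle-6Vq .
\]
Now multiply by $V^2$.

(iv) We have $V=\kappa s+O(s^2)$. The function $\kappa^2-P$ vanishes on $S$, and
\[
\partial_s(\kappa^2-P)=2V\,T(\nabla V,\partial_s)=2\kappa^2s\,T(\nu,\nu)+O(s^2).
\]
Hence $q$ is smooth up to $S$ and equals $T(\nu,\nu)$ there. As $S$ is totally geodesic, $K=1+T(\nu,\nu)$ by Lemma~\ref{lem:basic}(i), while $\Ric(\nu,\nu)=2-T(\nu,\nu)$.

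(v) Suppose that $q(x)=0$ for some $x\in S$. The integral curve of $\nabla V$ starting at $x$ enters $\inte M$, and $q$ vanishes along it by (i) and (ii). So $P\le\kappa^2$ attains its maximum at an interior point. By Lemma~\ref{lem:basic}(ii) and the strong maximum principle, $P$ is constant and $T\equiv0$. Then $\Hess V=-Vg$, and Theorem~\ref{thm:Reilly} applies.
\end{proof}

\begin{proposition}\label{prop:horizon}
On $S$ we have
\begin{equation}\label{eq:horizon}
q\Bigl(\Hess_Sq+\tfrac32q(q-2)\,g_S\Bigr)\ge\tfrac43\,dq\otimes dq .
\end{equation}
\end{proposition}

\begin{proof}
Near $S$, decompose the Codazzi tensor $B+\kappa^2g=V^2Q$ as
\[
B+\kappa^2g=\alpha\,ds\otimes ds+ds\otimes\omega+\omega\otimes ds+\eta ,
\]
where $\omega$ and $\eta$ are tangent to the level sets of $s$. Let $A=\Hess s$, let $D$ be the connection of the level sets, and let a prime denote $\nabla_{\partial_s}$. We use $\nabla_{\partial_s}\partial_s=0$, $\nabla_X\partial_s=AX$ and $\nabla_XY=D_XY-A(X,Y)\partial_s$ for tangential $X,Y$. Two components of the Codazzi equation then read
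\begin{align}
\omega'(X)&=X(\alpha)-2\omega(AX),\label{eq:omega}\\
\eta'(X,Y)&=(D_X\omega)(Y)+\alpha A(X,Y)-\eta(AX,Y).\label{eq:eta}
\end{align}
We regard these as linear ordinary differential equations along the normal geodesics, in a parallel frame. Since $Q$ is smooth up to $S$, both $\omega$ and $\eta$ vanish at $s=0$. In the expansions below, $q$ and its derivatives are evaluated on $S$.

By Lemma~\ref{lem:q}(iv), $Q(\nu,\nu)=3q$, so
\[
\alpha=3\kappa^2q\,s^2+O(s^3).
\]
As $S$ is totally geodesic, $A=O(s)$. Integrating \eqref{eq:omega} gives
\[
\omega=\kappa^2s^3\,dq+O(s^4).
\]
The first two terms on the right of \eqref{eq:eta} are therefore $O(s^3)$, and so $\eta=O(s^4)$. In particular the tangential part of $Q$ vanishes on $S$, that is, $T=-\frac q2g_S$ on $TS$. By Lemma~\ref{lem:basic}(i), every plane containing $\nu$ has sectional curvature $1-\frac q2$, and the Riccati equation for $A$ yields
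\[
A=\bigl(\tfrac q2-1\bigr)s\,g_S+O(s^2).
\]
Inserting this in \eqref{eq:eta} and integrating, we find
\[
\eta=\frac{\kappa^2s^4}{4}\Bigl(\Hess_Sq+\tfrac32q(q-2)\,g_S\Bigr)+O(s^5).
\]
Finally, $B+\kappa^2g\ge0$ implies $\alpha\,\eta(X,X)\ge\omega(X)^2$ for every tangential $X$. Dividing by $\frac34\kappa^4s^6$ and letting $s\to0$ gives \eqref{eq:horizon}.
\end{proof}

\begin{lemma}\label{lem:nariai}
If $q\equiv2$ on $S$, then $(M,g,V)$ is the Nariai system or its quotient.
\end{lemma}

\begin{proof}
For small $\delta>0$, the component $\Omega$ of $\{V\le\delta\}$ containing $S$ is a collar swept out by the integral curves of $\nabla V$ that start on $S$. By Lemma~\ref{lem:q}(i) and (ii), $0\le q\le2$ in $\Omega$. By Lemma~\ref{lem:q}(i)--(iii) and the divergence theorem,
\[
0\le\int_\Omega3V^3q(2-q)\le\int_\Omega V^3(6q-2|T|^2)=\int_{\Omega\cap\{V=\delta\}}V^3\,\frac{\langle\nabla q,\nabla V\rangle}{|\nabla V|}\le0 .
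\]
Hence $q\equiv2$ and $|T|^2\equiv6$ in $\Omega$.

By Lemma~\ref{lem:q}(ii), $n=\nabla V/|\nabla V|$ is an eigenvector of $T$ with eigenvalue $2$. The other two eigenvalues have sum $-2$, and their squares have sum $2$, so both equal $-1$. Thus $\Hess V=-3V\,n\otimes n$, which implies that $n$ is parallel. So $\Omega$ is the Riemannian product of an interval and $S$. The projection onto $S$ does not increase area, so the interior slices are locally area-minimizing, and Theorem~\ref{thm:Far}(ii) concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:models}, $\lambda_1(S)<0$ for the de Sitter system, and $\lambda_1(S)=0$ for the Nariai system and its quotient. Assume that the system is not de Sitter. By Lemma~\ref{lem:q}(iv) and (v), $q=K-1>0$ on $S$, so $u=q^{-1/3}$ is smooth and positive. Since
\[
\Hess_Su=-\tfrac13q^{-4/3}\Bigl(\Hess_Sq-\frac4{3q}\,dq\otimes dq\Bigr),
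\]
Proposition~\ref{prop:horizon} says that
\[
\Gamma:=\tfrac12(q-2)\,u\,g_S-\Hess_Su\ge0 .
\]
This is \eqref{eq:matrix}. Note that $\tr\Gamma=-L_Su$. If $\phi>0$ is a first eigenfunction of $L_S$, then
\[
\lambda_1(S)\int_S\phi\,u=-\int_S\phi\,L_Su=\int_S\phi\,\tr\Gamma\ge0 .
\]
Hence $S$ is stable.

Suppose that $\lambda_1(S)=0$. Then $\tr\Gamma\equiv0$, so $\Gamma\equiv0$ and the gradient of $u$ is a conformal vector field on $S$. Since $K=1+u^{-3}$, Theorem~\ref{thm:KW} gives
\[
0=\int_S\langle\nabla u,\nabla K\rangle=-3\int_Su^{-4}|\nabla u|^2 .
\]
So $u$ is constant, and $\Gamma\equiv0$ forces $q\equiv2$. By Lemma~\ref{lem:nariai}, the system is the Nariai system or its quotient.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cold}]
The system is not de Sitter, because it has at least two horizons. It is not the Nariai system or its quotient, because it has an unstable horizon. By Theorem~\ref{thm:main}, every horizon of largest surface gravity is strictly stable, so the unstable horizon is not one of them.
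\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nohair}]
By Theorem~\ref{thm:Far}(i), $E\equiv0$, so Theorem~\ref{thm:main} applies with $S=\partial M$. It gives the equivalence of (i) and (ii). On a minimal surface $\Sigma$ in the open hemisphere, the height function satisfies $\Delta_\Sigma V=-2V<0$, so $\Sigma$ cannot be closed. Thus (i) implies (iii).

Conversely, suppose that the system is not de Sitter. If it is the quotient of the Nariai system, the slices near the horizon are closed embedded minimal surfaces in $\inte M$. Otherwise $\partial M$ is strictly stable by Theorem~\ref{thm:main}, and Theorem~\ref{thm:Song} provides such a surface. In both cases (iii) fails.
\end{proof}

\begin{remark}[The area gap]\label{rem:gap}
In cases (ii) and (iii) of Theorem~\ref{thm:main}, $S$ is a sphere because $K>0$. Dividing $L_Su\le0$ by $u$ and integrating, we obtain
\[
\Lambda|S|+\frac19\int_S\bigl|\nabla\log(K-\Lambda/3)\bigr|^2\le4\pi .
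\]
For a connected horizon this refines the area gap of \cite{Amb17,Far26}.
\end{remark}

\section{Complete spacetimes and closed manifolds}\label{sec:applications}

\begin{lemma}\label{lem:trapped}
Let $(\mathcal N,\gamma)$ be a globally hyperbolic extension of a static vacuum system, and let $S$ be a horizon with $\lambda_1(S)\ne0$. Then the chronological future of $S$ contains closed spacelike surfaces, arbitrarily close to $S$, whose two future null expansions both have the sign of $-\lambda_1(S)$.
\end{lemma}

\begin{proof}
Let $\mathcal C\supset M$ be the Cauchy hypersurface and $k$ its second fundamental form. By continuity, $k=0$ and $\Ric_\gamma=3\gamma$ at all points of $M$, including $S$. Extend a first eigenfunction $\phi>0$ of $L_S$ to a positive function near $S$, and deform $\mathcal C$ to the future with initial normal speed $\phi$. At points of $M$, the induced metric and the second fundamental form have first variations
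\[
\dot g=2\phi k=0,\qquad \dot k=\Hess\phi-\phi\,(\Ric_g-3g).
\]
The null expansions of the deformed surface are $\theta_\pm=\tr_Sk\pm H$, where $H$ is its mean curvature in the deformed hypersurface. They vanish initially. Since $\dot g$ vanishes on $M$ together with its derivatives, $\dot H=0$. As $S$ is minimal and $R_g=6$,
\[
\dot\theta_\pm=\Delta_S\phi-\phi\bigl(6-\Ric_g(\nu,\nu)-6\bigr)=L_S\phi=-\lambda_1(S)\,\phi .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
The three systems have complete extensions: de Sitter space, the product $dS_2\times\Sph^2$, and the quotient of this product by a spatial reflection of $dS_2$ composed with the antipodal map.

Let $(M,g,V)$ be any other system, and suppose that it has a future null complete extension $(\mathcal N,\gamma)$, with Cauchy hypersurface $\mathcal C\supset M$. We may assume that $\partial_t$ is future-directed. By Theorem~\ref{thm:main} there is a strictly stable horizon $S$, and by Lemma~\ref{lem:trapped} there is a closed future-trapped surface $S'\subset J^+(S)$. We follow the argument of Penrose; see \cite[Chapter~14]{ONe83}. The null energy condition and completeness imply that $\partial J^+(S')$ is a non-empty compact achronal topological hypersurface contained in $J^+(S')$.

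Let $p$ be a maximum point of $V$. The curve $c(t)=(t,p)$ is a complete timelike geodesic, so it is inextendible and has closed image in $\mathcal N$. Extend its tangent to a smooth future timelike vector field on $\mathcal N$. Projection along the integral curves maps $\partial J^+(S')$ continuously and injectively into $\mathcal C$. The image is compact, and it is open by invariance of domain, so it is all of $\mathcal C$. Hence $c(t_0)\in J^+(S')\subset J^+(S)$ for some $t_0$, and $t_0\ge0$ because $S\subset\mathcal C$.

Follow a causal curve from $S$ to $c(t_0)$ backwards. It must leave the static spacetime, which does not contain points of $S$. Until it does, it is a past-inextendible causal curve of the static spacetime. Since $V$ vanishes linearly on $\partial M$, the metric $V^{-2}g$ is complete, and so $t\to-\infty$ along this curve. In particular it meets $\{0\}\times\inte M$. We have found a causal curve joining a point of $S$ to a point of $\inte M$. This is impossible, because a spacelike Cauchy hypersurface is acausal.
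\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
By \cite{FM75}, $R_g$ is constant and $0$ is a regular value of $V$. Tracing the equation gives $\Delta V=-\frac12R_gV$. As $V$ is not constant, $R_g>0$ and $V$ changes sign. The closure of each component of $\{V\neq0\}$, with potential $|V|$, is a static vacuum system with $\Lambda=R_g/2$.

Let $S$ be a component of $V^{-1}(0)$ on which $|\nabla V|$ is largest. It is a horizon of largest surface gravity for both adjacent systems. If $S$ is unstable, then both are hemispheres by Theorem~\ref{thm:main}. Their union is $N$, which is then simply connected and of constant curvature. If $S$ is stable, it is a sphere, because $K>0$ by Theorem~\ref{thm:main}.
\end{proof}

\section{Final remarks}\label{sec:final}

\begin{remark}[Charged black holes]\label{rem:charge}
Theorem~\ref{thm:main} does not extend to electrostatic systems with several horizons. In the lukewarm Reissner--Nordstr\"om--de Sitter systems \cite{Rom92}, with $V^2=(1-m/r)^2-r^2$ and $0<m<1/4$, the black-hole horizon and the unstable cosmological horizon have the same surface gravity.
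\end{remark}

\begin{remark}[Higher dimensions]\label{rem:dimension}
Gibbons, Hartnoll and Pope \cite{GHP03} obtained static systems with connected horizon from the non-round Einstein metrics $dr^2+b_1(r)^2g_{\Sph^2}+b_2(r)^2g_{\Sph^2}$ of B\"ohm on $\Sph^5$. Here
\[
g=dr^2+b_1^2d\theta^2+b_2^2g_{\Sph^2},\qquad V=b_1\sin\theta,\qquad 0\le\theta\le\pi .
\]
The normal component of the Killing field $\partial_\theta$ is a Jacobi field on the horizon which changes sign, so the horizon is unstable. Thus Theorem~\ref{thm:nohair} is false when $\dim M=4$.
\end{remark}

\emph{Open problems.}
\begin{enumerate}
\item Is there a static vacuum system on the $3$-ball with strictly stable horizon? By Theorem~\ref{thm:main} and \cite[Theorem~7]{Far26}, this is all that remains of the conjecture in its simply connected form. Such a system would satisfy \eqref{eq:matrix}, contain a closed minimal surface in its interior, and have no complete globally hyperbolic extension. Our arguments do not involve the fundamental group, whereas an answer presumably must.
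\item Is Schwarzschild--de Sitter the only static vacuum system with one cosmological horizon and one other horizon? Corollary~\ref{cor:cold} shows that the two surface gravities are ordered as in that family. Uniqueness is known under assumptions on the set where $V$ is maximal \cite{BM20,BCM19}.
\item Is the cosmological horizon colder than \emph{every} other horizon of a static vacuum system?
\end{enumerate}

\end{document}
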